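\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Secant varieties in arbitrary characteristic]{Secant varieties of reduced locally planar curves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

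\begin{abstract}
We prove the Sidman--Vermeire conjecture on secant varieties in every characteristic, and for all connected reduced curves with planar singularities, irreducible or not. In particular, the variety of secant $k$-planes of a linearly normal embedding is arithmetically Cohen--Macaulay once every connected subcurve $Y$ has degree at least $2p_a(Y)+2k+1$. Without planarity this can fail in all large degrees.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $\K$ is algebraically closed, of arbitrary characteristic. A \emph{curve} is a connected reduced projective scheme of pure dimension one. It is \emph{locally planar} if its Zariski tangent spaces have dimension at most two. A \emph{subcurve} is a nonempty union of irreducible components. For a curve $C\subset\PP^r$, let $\Sigma_k$ be the closure of the union of the $k$-planes spanned by $k+1$ points of $C$, with its reduced structure.

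Sidman and Vermeire \cite{SV} proved that in characteristic zero $\Sigma_1$ is arithmetically Cohen--Macaulay (ACM) when $C$ is smooth and linearly normal, of genus $g$ and degree at least $2g+3$. We prove the following.

\begin{thm}\label{main}
Let $C$ be a locally planar curve, let $k\geq0$, and let $L$ be a line bundle such that
\[
\deg L|_Y\ \geq\ 2p_a(Y)+2k+1
\]
for every connected subcurve $Y\subseteq C$. Then $L$ embeds $C$ in $\PP^r=\PP(H^0(L))$, and $\Sigma_k\subseteq\PP^r$ is ACM of dimension $2k+1$.
\end{thm}

We also describe both ends of the minimal free resolution of the homogeneous coordinate ring $S_{\Sigma_k}=S/I_{\Sigma_k}$, where $S=\Sym H^0(L)$. Put $\beta_{i,j}=\dim\Tor_i^S(S_{\Sigma_k},\K)_j$. Property $N_{k+2,p}$ means that $\beta_{i,j}=0$ whenever $1\le i\le p$ and $j\neq i+k+1$.

\begin{thm}\label{betti}
In the situation of Theorem~\ref{main}, put $g=p_a(C)$.
\begin{enumerate}
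\item If $p\ge0$ and $\deg L|_Y\geq 2p_a(Y)+2k+1+p$ for every connected subcurve $Y$, then $\Sigma_k$ satisfies $N_{k+2,p}$.
\item If $g>0$, then $\reg S_{\Sigma_k}=2k+2$ and $\beta_{r-2k-1,r+1}=\binom{g+k}{k+1}$.
\item If $g=0$ and $\Sigma_k\neq\PP^r$, then $\reg S_{\Sigma_k}=k+1$.
\end{enumerate}
\end{thm}

For smooth curves in characteristic zero, these two theorems are the conjecture made in \cite{SV}. They show that the conjecture holds in every characteristic with the same bound $\deg L\geq 2g+2k+1+p$. For smooth $C$ we deduce that $\Sigma_k$ is projectively normal (Corollary~\ref{normal}). The theorems also apply to every stable curve embedded by $\omega_C^{\nu}$ with $\nu\geq 2k+3+p$, and they imply that secant varieties specialize flatly, even in mixed characteristic (Corollary~\ref{flat}).

One would like to drop the hypothesis on the singularities altogether, but this is impossible. Example~\ref{nonplanar} gives integral local complete intersection curves for which $\Sigma_k$ is not Cohen--Macaulay, for every $k\geq1$ and all large degrees. We do not determine which nonplanar singularities can be allowed, and we do not treat nonreduced curves.

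Let us recall what was known. The case $k=0$ of a smooth curve is due to Castelnuovo and Green \cite{Gr1}. Ein, Niu and Park \cite{ENP1,ENP2} proved the conjecture of \cite{SV} for all $k$, for smooth curves in characteristic zero. This is the closest earlier work. They also show that the bound is sharp: $\Sigma_1$ need not be Cohen--Macaulay in degree $2g+2$. The characteristic enters \cite{SV} through Kawamata--Viehweg vanishing. It enters \cite{ENP1} when, for instance, cohomology on a symmetric product is split off from cohomology on the Cartesian product. For reducible curves, our numerical condition is the one in the embedding theorem of Catanese, Franciosi, Hulek and Reid \cite{CFHR}. The case $k=0$ of Theorem~\ref{main} is due to Franciosi and Tenni \cite{FT}, and versions of Green's theorem for reducible curves appear in \cite{BF,Ran}. Secant varieties of line arrangements are studied in \cite{BRSV}; our hypothesis excludes lines when $k\geq1$.

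The paper is organized as follows. In \S2 we set up secant bundles, as in \cite{Be,ENP1}, over the Hilbert scheme of points of $C$. Theorem~\ref{main} is proved in \S3 and Theorem~\ref{betti} in \S4. From \cite{ENP1} we take the plan of studying $I_{\Sigma_{k-1}}/I_{\Sigma_k}$ through exterior powers of a kernel bundle, and of dualizing it. The vanishings that this plan requires are obtained differently, in two steps.

The first step (Theorem~\ref{acyclic}) concerns twists by a line bundle without cohomology. On smooth curves in characteristic zero, such twists give the Ulrich sheaves of Agostini, Kummer and Park \cite{AKP}. Our proof deforms $C$ and bounds the support of a direct image, in the spirit of Arinkin's work on compactified Jacobians \cite{Ar}. The second step (Theorem~\ref{linsyz}) extends the case of curves of Green's linear syzygy theorem \cite{Gr2} to Hilbert schemes. Its proof assembles the cohomology of all the Hilbert schemes of $C$ into one module over a polynomial ring, whose variables add a point. A comparison of Hilbert series then gives the ACM property.

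\section{Setup and notation}

Until Example~\ref{nonplanar}, $C$ is a locally planar curve with dualizing sheaf $\omega$. The letters $x,y$ denote smooth points of $C$. A nonzero section of a line bundle is nonzero at some smooth point, and every line bundle comes from a divisor supported on smooth points. A line bundle $\alpha$ is \emph{acyclic} if $H^0(\alpha)=H^1(\alpha)=0$. For a line bundle $L$ we put $V=H^0(L)$ and $S=\Sym V$, with irrelevant ideal $\m$. We say that $L$ \emph{separates $n$ points} if $V\to H^0(L|_\zeta)$ is onto for all subschemes $\zeta$ of length at most $n$. For $e\geq0$ consider the condition
\begin{equation}\tag{$*_e$}
\deg L|_Y\geq 2p_a(Y)+e\quad\text{for every connected subcurve }Y.
\end{equation}
If $e\ge1$ and $L$ satisfies $(*_e)$, then $L(-x)$ satisfies $(*_{e-1})$.

\begin{lemma}\label{numerical}
Suppose that $L$ satisfies $(*_e)$.
\begin{enumerate}
\item $H^1(L\otimes\I_\zeta)=0$ for every $\zeta$ of length at most $e+1$. In particular $H^1(L)=0$, and $L$ separates $e+1$ points.
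\item $h^0(L\otimes\I_Y)+h^0(\omega_Y)\leq h^0(L)-e-1$ for every subcurve $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\omega_Y\subseteq\omega$ is the subsheaf of sections supported on $Y$. Part (1) is the argument of \cite{CFHR}. Given a nonzero map $L\otimes\I_\zeta\to\omega$, let $Y$ be a connected component of the support of its image. We get an injection $L\otimes\I_\zeta\mO_Y\to\omega_Y$. Comparing Euler characteristics gives $\deg L|_Y\leq2p_a(Y)-2+(e+1)$, a contradiction.

For (2), let $\psi(Y)$ be the left side, and take $Y$ maximal among the subcurves maximizing $\psi$. Suppose there is a nonzero map $L\otimes\I_Y\to\omega$. The support $Y'$ of its image has no component in common with $Y$. The kernel is $L\otimes\I_{Y\cup Y'}$ and the image lies in $\omega_{Y'}$. As $\omega_Y\oplus\omega_{Y'}\subseteq\omega_{Y\cup Y'}$, we get $\psi(Y)\leq\psi(Y\cup Y')$, contrary to the choice of $Y$. So $H^1(L\otimes\I_Y)=0$. If the $Y_i$ are the connected components of $Y$, it follows that
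\[
\psi(Y)=h^0(L)-\sum_i\bigl(\deg L|_{Y_i}+1-2p_a(Y_i)\bigr)\leq h^0(L)-e-1.\qedhere
\]
\end{proof}

Let $H_n$ be the Hilbert scheme of subschemes $\xi\subset C$ of length $n$. For a line bundle $B$ on $C$, let $E_{n,B}$ be the rank $n$ bundle on $H_n$ with fibers $H^0(B|_\xi)$. Put
\[
T_n(B)=\det E_{n,B}\otimes(\det E_{n,\mO})^{-1},\qquad A_{n,L}=\det E_{n,L}\otimes\det E_{n,\mO}.
\]
We drop subscripts when they are clear; in particular $E=E_{n,L}$ and $A=A_{n,L}$. The bundle $T(B)$ is the norm of $B$. It is multiplicative in $B$, and its fiber at a reduced scheme $\{x_1,\dots,x_n\}$ is $\bigotimes B|_{x_i}$. We write $T(x)$ for $T(\mO_C(x))$.

We use the following fact, valid in every characteristic \cite{Pr}. The subschemes of length $a$ supported at a given point of a smooth surface form an irreducible family of dimension $a-1$. Hence those which are not curvilinear form a family of dimension at most $a-2$.

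\begin{lemma}[cf.\ \cite{AIK}]\label{hilb}
The scheme $H_n$ is a reduced local complete intersection of pure dimension $n$, and $\omega_{H_n}\cong\det E_{n,\omega}$. The sets of $n$ distinct smooth points are dense in $H_n$, and the noncurvilinear schemes have codimension at least two. For a flat family of locally planar curves, the relative Hilbert scheme is flat.
\end{lemma}

\begin{proof}
By \cite{AK}, $C$ lies on a smooth surface $F$. Then $H_n$ is the zero scheme of a section of the rank $n$ bundle attached to $\mO_F(C)$ on $F^{[n]}$, which is smooth of dimension $2n$. By the fact above, the $\xi\in H_n$ which meet the singular locus form a set of dimension at most $n-1$, and the noncurvilinear ones a set of dimension at most $n-2$. This gives the statements on the structure of $H_n$. The same presentation exists locally in a flat family, which gives flatness.

By adjunction it remains to see that $\omega_{F^{[n]}}$ is the norm of $\omega_F$. This is clear over reduced schemes. To extend it in codimension one it suffices, \'etale locally, to treat two points $(z_i,w_i)$ of $\A^2$. In the chart of ideals $(z^2-a_1z+a_2,\ w-b_1z-b_2)$ one has $da_1\wedge da_2\wedge db_1\wedge db_2=\pm dz_1\wedge dw_1\wedge dz_2\wedge dw_2$, as required.
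\end{proof}

Let $W_n=W_n(L)=\Spec_{H_n}\Sym E$. Its points are pairs $(\xi,\phi)$ with $\phi\in H^0(L|_\xi)^*$. We use the same symbol for a bundle or divisor on $H_n$ and for its pullback to $W_n$. Thus $H^q(W_n,\F)=\bigoplus_{m\geq0}H^q(H_n,\Sym^mE\otimes\F)$ is graded. The symbol $\{-j\}$ raises degrees by $j$.

Multiplication $E_{n,\mO}\otimes E\to E$ is locally an $n\times n$ matrix with entries in $E$. Let $\Delta_{n,L}\in\Sym^nE$ be its determinant, and let $Z_n=Z_n(L)\subset W_n$ be the zero scheme of $\Delta_{n,L}$. The radical of the pairing $(f,s)\mapsto\phi(fs)$ is an ideal of $\mO_\xi$. So $(\xi,\phi)\in Z_n$ exactly when $\phi$ factors through a proper subscheme of $\xi$. By convention $W_0$ is a point, $\Delta_{0,L}=1$ and $Z_0=\emptyset$.

\begin{lemma}\label{point}
For $n\ge1$, the map $i_x\colon H_{n-1}\to H_n$ given by $\I_\xi\mapsto\I_\xi(-x)$ is an isomorphism onto a Cartier divisor $X_x$. We have $\mO(X_x)=T(x)$, $i_x^*T_n(B)=T_{n-1}(B)\otimes B|_x$, and exact sequences
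\begin{gather}
0\to E_{n,L(-x)}\to E_{n,L}\to\mO_{X_x}\to0,\label{sa}\\
0\to E_{n-1,L(-x)}\to E_{n,L}|_{X_x}\to\mO_{X_x}\to0,\label{sb}\\
0\to T_{n-1}(-x)\to E_{n,L}|_{X_x}\to E_{n-1,L}\to0.\label{sc}
\end{gather}
Let $\epsilon$ be a local equation of $X_x$ and $\tau$ a local generator of the subbundle in \eqref{sc}. Over the completed local ring at any point of $X_x$, the following hold up to units.
\begin{enumerate}
\item $\Delta_{n,L(-x)}=\epsilon\Delta_{n,L}$.
\item $\Delta_{n,L}|_{X_x}=\tau\Delta_{n-1,L(-x)}$.
\item $\Delta_{n,L}=t\Delta'+\Delta''$, where $t\in E_{n,L}$ generates the quotient in \eqref{sa}, $\Delta'$ and $\Delta''$ lie in $\Sym E_{n,L(-x)}$, and $\Delta'|_{X_x}=\Delta_{n-1,L(-2x)}$.
\end{enumerate}
Finally, if $H^1(L)=0$, the inclusion in \eqref{sc} extends to a map $T_n(-x)\to E_{n,L}$ on $H_n$.
\end{lemma}

\begin{proof}
Let $\mO$ be the completed local ring at a scheme containing $x$ with multiplicity $\nu$. The part of the universal subscheme away from $x$ contributes the same summand to each bundle and the same factor to each determinant, so we ignore it. The part at $x$ is $\mO[[z]]/(P)$ with $P=zP'+\epsilon$ monic of degree $\nu$, and $E_{n,L(-ix)}=z^i\mO[[z]]/(z^iP)$. The divisor $X_x$ is $\{\epsilon=0\}$, and the inverse of $i_x$ replaces $P$ by $P'$. This gives \eqref{sa}, \eqref{sb} and (1), and hence the formulas for $T$.

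The kernel of $E_{n,L}|_{X_x}\to E_{n-1,L}$ is generated by $P'$. This is the image of $-\epsilon z^{-1}$ under $E_{n,L(x)}(-X_x)\to E_{n,L}$, which gives \eqref{sc}. It also gives the last assertion, since $L(x)$ has a section not vanishing at $x$ when $H^1(L)=0$.

We have $\Delta_{n,L}=\det(z^{i+j})_{0\leq i,j<\nu}$. Every entry except the corner $t=z^0$ lies in $E_{n,L(-x)}$, and (3) follows. For (2), index the rows by the basis $P',1,\dots,z^{\nu-2}$ instead. On $X_x$ the first row becomes $(P',0,\dots,0)$.
\end{proof}

We shall often use the sequence
\begin{equation}\label{sT}
0\to T(B(-x))\to T(B)\to T(B)|_{X_x}\to0.
\end{equation}
It is combined with the filtration of $\Sym^mE|_{X_x}$ given by \eqref{sb}, whose quotients are the bundles $\Sym^{i}E_{n-1,L(-x)}$ for $0\leq i\leq m$.

Suppose that $L$ separates $n$ points. Then $W_n$ is a subbundle of $H_n\times V^*$, and the projection $\beta\colon W_n\to V^*$ is proper. Let $R_n=R_n(L)\subseteq H^0(W_n,\mO)$ be the coordinate ring of its image. By Lemma~\ref{hilb},
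\[
R_0=\K,\qquad R_{k+1}=S_{\Sigma_k}.
\]
If $L$ separates $2n$ points, then $\langle\xi\rangle\cap\langle\xi'\rangle=\langle\xi\cap\xi'\rangle$ for $\xi,\xi'\in H_n$, where brackets denote linear spans. In that case $\beta$ is injective off $Z_n$, so $\dim R_n=2n$.

\begin{lemma}\label{divisor}
For $n\geq1$ the Cartier divisors $Z_n$ and $Z_n+X_x$ on $W_n$ are reduced, and
\[
\mO(-Z_n)=A\{-n\},\qquad\omega_{W_n}(Z_n)=T(\omega).
\]
If $L$ separates $n$ points, the images of these divisors under $\beta$ have coordinate rings $R_{n-1}(L)$ and $R_{n-1}(L(-x))[t]$, where $t$ is a variable.
\end{lemma}

\begin{proof}
Over $n$ distinct points, $\Delta_{n,L}$ is the product of the $n$ coordinates. Over a curvilinear scheme it is not identically zero. By Lemma~\ref{hilb}, every component of $Z_n$ therefore dominates a component of $H_n$, and $Z_n$ is generically reduced. So is $Z_n+X_x$. Both are Cohen--Macaulay, hence reduced. The formulas follow from the definition of $\Delta_{n,L}$ and from $\omega_{W_n}=\omega_{H_n}\otimes\det E\{-n\}$.

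The description of the points of $Z_n$ gives $\beta(Z_n)=\beta(W_{n-1})$. This is contained in $\beta(X_x)$. By \eqref{sb}, $\beta(X_x)$ is the preimage of $\beta(W_{n-1}(L(-x)))$ under $V^*\to H^0(L(-x))^*$.
\end{proof}

For a line bundle $\F$ on $W_n$, Grothendieck duality for $\beta$ and graded local duality give
\begin{equation}\label{duality}
H^{2n-q}_\m\bigl(R\Gamma(W_n,\F)\bigr)^\vee\cong H^q(W_n,\F^{-1}\otimes\omega_{W_n}),
\end{equation}
where $\vee$ is the graded dual. The same holds on $Z_n$, with $2n-1$ in place of $2n$ and $\omega_{Z_n}=T(\omega)$.

\section{$\Sigma_k$ is ACM}

We first prove two vanishing theorems which do not involve the degree bound. We then apply them to the rings $R_n$.

\subsection{Vanishings on $Z_n$}

The following dimension count is the main use of planarity. Fix $n\geq2$, and embed $C$ in $\PP^r$ by a line bundle satisfying $(*_{2n})$. The normal bundle $N$ receives a generically surjective map from $\mO_C(1)^{r+1}$. So Lemma~\ref{numerical} gives
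\begin{equation}\label{jets}
H^1(\mO_C(1)\otimes\I_\zeta)=H^1(N\otimes\I_\zeta)=0\quad\text{for $\zeta$ of length at most $2n+1$}.
\end{equation}
As $C$ is a local complete intersection, the Hilbert scheme of $\PP^r$ is smooth at $[C]$. Let $U$ be a smooth connected \'etale neighborhood of $[C]$. Take it so small that every fiber $C_u$ is a nondegenerate, linearly normal, locally planar curve satisfying \eqref{jets}.

\begin{lemma}\label{count}
Let $\Theta$ be the set of $(u,\xi,\xi',q)$ such that $\xi,\xi'\subset C_u$ have length $n$, the scheme $\xi\cap\xi'$ contains a singular point of $C_u$, and $q\in\langle\xi\cap\xi'\rangle$. Then $\dim\Theta\leq\dim U+2n-3$.
\end{lemma}

\begin{proof}
Mark a singular point $o\in\xi\cap\xi'$. Let $\zeta=\xi\cup\xi'$, of length $\ell$. Let $\zeta^+$ be the union of $\zeta$ with the first infinitesimal neighborhood of $o$ in $C_u$. Its length is $\ell+\kappa\le 2n+1$, where $2-\kappa$ is the embedding dimension of $\zeta$ at $o$. After stratifying, we may fix $\kappa$ and the lengths of $\xi$, $\xi'$ and $\xi\cap\xi'$ at each point of $\zeta$. We may also assume that a fixed linear projection $\A^r\to\A^2$ of an affine chart embeds $\zeta^+$.

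Let $\delta$ be the dimension of the family of images of $(\xi,\xi',o)$ in $\A^2$. We claim that
\begin{equation}\label{delta}
\delta-\kappa\leq2\ell-2.
\end{equation}
Consider a point where $\xi,\xi'$ have lengths $a\geq b$, in some order, and $\xi\cap\xi'$ has length $c$. Then $\zeta$ has length $\lambda=a+b-c$ there. The point contributes at most $a+1\leq2\lambda$ to $\delta$ if $b=0$. It contributes at most $a+b=2\lambda-(a+b-2c)$ if $b>0$. So it is enough to show that $o$ contributes at most $2\lambda-2+\kappa$.

This is clear if $a+b-2c\geq2$. Otherwise $c=b$, $\lambda=a$, and $a-b\leq1$. If $a=b$, the two schemes agree at $o$; the contribution is at most $a+1$, and $\kappa\geq3-a$. If $a=b+1$, the contribution is at most $2a-1$. In this case either $\kappa\geq1$, or the larger scheme is not curvilinear and the contribution is at most $2a-2$. This proves \eqref{delta}.

The image of $\zeta^+$ is determined by the images of $\xi,\xi',o$. Its lifts to $\A^r$ form a space of dimension $(r-2)(\ell+\kappa)$. For a given lift, the scheme of those $u$ with $\zeta^+\subset C_u$ has tangent spaces $H^0(N\otimes\I_{\zeta^+})$. By \eqref{jets} these have dimension $\dim U-(r-1)(\ell+\kappa)$. So the triples $(u,\xi,\xi')$ form a set of dimension at most $\dim U+\delta-\ell-\kappa\leq\dim U+\ell-2$. The point $q$ adds $2n-\ell-1$.
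\end{proof}

\begin{thm}\label{acyclic}
Let $L$ be any line bundle and let $\alpha$ be acyclic. Then $H^q(Z_n(L),T(\alpha))=0$ for all $q$ and all $n\geq1$.
\end{thm}

\begin{proof}
We use induction on $n$, for all locally planar curves at once. Since $Z_1=C$, we may assume $n\geq2$. Write $N^q(L,\alpha)$ for the group in question.

\emph{Step 1: the natural map $N^q(L(-x),\alpha)\to N^q(L,\alpha)$ is an isomorphism.} Let $\mathcal R'=\Sym E_{n,L(-x)}\subset\mathcal R=\Sym E_{n,L}$ and $\Delta=\Delta_{n,L}$. Filter $\mathcal R$ by the $\mathcal R'$-submodules $F_i$ generated by elements of degree at most $i$. Locally $\mathcal R=\mathcal R'[t]/(\epsilon t-s)$ with $s\in E_{n,L(-x)}$. So \eqref{sa} gives $F_i/F_{i-1}\cong\mathcal R'|_{X_x}\{-i\}$ for $i\geq1$.

By Lemma~\ref{point}(1), the map $\mO_{Z_n(L(-x))}\to\mO_{Z_n(L)}$ has the same kernel and cokernel as
\[
\Delta\mathcal R/\epsilon\Delta\mathcal R'\longrightarrow\mathcal R/\mathcal R'.
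\]
By Lemma~\ref{point}(3) this map sends $\Delta F_i$ into $F_{i+1}$. On each graded piece it is multiplication by the nonzerodivisor $\Delta_{n-1,L(-2x)}$ on $\mathcal R'|_{X_x}$. So it is injective. By \eqref{sb} for $L(-x)$, its cokernel has a filtration, finite in each degree, whose quotients are shifted copies of $\mO_{Z_{n-1}(L(-2x))}$. By induction these have no cohomology after tensoring with $T(\alpha)$.

We may therefore assume that $L$ satisfies $(*_{2n})$. Choose $U$ as above, in such a way that $\alpha$ extends to a line bundle which is acyclic on every $C_u$.

\emph{Step 2: the modules $N^q(L,\alpha)$ have finite length.} Let $\eta$ be a divisor of degree at most $n$ supported on smooth points. Then $L(-\eta)$ separates $n$ points. By Step 1, $N^q(L,\alpha)$ is finitely generated over $\Sym H^0(L(-\eta))$. So the support of the associated sheaf on $\PP^r$ is disjoint from $\langle\eta\rangle$. The same holds for every $C_u$.

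Let $\mathcal D\to U$ be the family of the projectivizations of the cones $Z_n$. It is flat, and $\mathcal D$ is Cohen--Macaulay of pure dimension $\dim U+2n-2$. Let $\gamma\colon\mathcal D\to U\times\PP^r$ be the natural map, and put $\mathcal G=R\gamma_*T(\alpha)$. By flatness, the derived restriction of $\mathcal G$ to $\{u\}\times\PP^r$ has as its cohomology the sheaves just considered. We must show that $\mathcal G=0$.

Suppose that $G$ is a component of the support of $\mathcal G$, with generic point $w$. Let $f=\dim\gamma^{-1}(w)$. If $(u,q)\in G$ and $q\in\langle\xi\rangle\cap\langle\xi'\rangle=\langle\xi\cap\xi'\rangle$, then $\xi\cap\xi'$ contains a singular point of $C_u$, by the first paragraph of this step. Hence $\gamma^{-1}(G)\times_G\gamma^{-1}(G)\subseteq\Theta$, and Lemma~\ref{count} gives
\[
\dim G+2f\leq\dim\mathcal D-1.
\]
So every point of $\gamma^{-1}(w)$ has codimension at least $f+1$ in $\mathcal D$. As $\mathcal D$ is Cohen--Macaulay, $R\Gamma_{\m_w}(\mathcal G_w)$ has cohomology only in degrees $>f$. But the cohomology of $\mathcal G_w$ has finite length, so $R\Gamma_{\m_w}(\mathcal G_w)=\mathcal G_w$, and this has cohomology only in degrees $\leq f$. Thus $\mathcal G_w=0$, a contradiction.

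\emph{Step 3.} The bundle $\alpha'=\omega\otimes\alpha^{-1}$ is also acyclic. By Step 2 and duality on $Z_n$,
\[
N^q(L,\alpha)^\vee\cong N^{2n-1-q}(L,\alpha').
\]
So it suffices to prove the vanishing for $q\geq n$. It is clear for $q>n=\dim H_n$. The module $N^n(L,\alpha)$ is a quotient of $S\otimes H^n(H_n,T(\alpha))$, and $H^n(H_n,T(\alpha))$ is dual to $H^0(\det E_{n,\alpha'})$. For a set $\eta$ of $n-1$ smooth points, $\det E_{n,\alpha'}$ restricts to $\alpha'(-\eta)$ on the curve $\eta+C\subset H_n$, by \eqref{sb}. This bundle has no sections. Such curves cover a dense subset of the reduced scheme $H_n$, so $H^0(\det E_{n,\alpha'})=0$.
\end{proof}

\begin{cor}\label{low}
If $H^0(B)=0$, then $H^q(H_n,\Sym^mE_{n,L}\otimes T(B))=0$ for every $L$ whenever $q+m<n$.
\end{cor}

\begin{proof}
We use induction on $n$ and on $h^1(B)$. If $B$ is acyclic, this is the degree $m$ part of Theorem~\ref{acyclic}, because $\mO_{Z_n}$ agrees with $\Sym E$ in degrees less than $n$. Otherwise choose $x$ with $h^1(B(x))=h^1(B)-1$. Then $H^0(B(x))=0$, and we apply \eqref{sT} to $B(x)$.
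\end{proof}

\subsection{Vanishings for the kernel bundle}

If $L$ separates $n$ points, let $M$ be the kernel of $V\otimes\mO_{H_n}\to E$. For a subcurve $Y$, let $h^0_Y(B)$ be the dimension of the space of sections of $B$ supported on $Y$.

\begin{thm}\label{linsyz}
Suppose that $H^1(L)=0$ and that $L$ separates $n$ points. If
\[
H^j(H_n,\wedge^aM\otimes T(B))\neq0\quad\text{for some }j<n,
\]
then there is a subcurve $Y$ with $h^0_Y(B)>0$ and $a-j<h^0(L\otimes\I_Y)+h^0_Y(B)$.
\end{thm}

\begin{proof}
Fix a finite set $D$ of smooth points having more than $2\max(0,\deg L|_{C_i},\deg B|_{C_i})$ points on each component $C_i$. We regard subsets of $D$ as divisors. Trivialize $B|_y$ for each $y\in D$, and let $Q=\K[u_y:y\in D]$, with $\deg u_y=1$.

A \emph{tower} is a sequence of coherent sheaves $\F_l$ on $H_l$, $l\geq0$, with commuting maps $u_y\colon\F_l\to i_{y*}\F_{l-1}$ for $y\in D$. For any line bundle $L'$, the sheaves $\Sym^mE_{l,L'}\otimes T_l(B)$ form a tower, by means of the surjection in \eqref{sc}. (Commutativity can be checked on reduced subschemes, where it is clear.) So we have a Koszul complex of towers $\mathcal K(L')$, whose term in cohomological degree $m$ is
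\[
\wedge^{a-m}H^0(L')\otimes\Sym^mE_{l,L'}\otimes T_l(B).
\]
For $L'=L$ and $l=n$ it is a resolution of $\wedge^aM\otimes T(B)$.

Given a bounded complex of towers $\F$, take global sections of Godement resolutions, dualize over $\K$, and sum over $l$. Godement resolutions are exact functors and commute with pushforward by closed embeddings. So this is an exact contravariant functor $\F\mapsto\mathsf M(\F)$ to complexes of graded $Q$-modules, and the $q$th homology of $\mathsf M(\F)$ in degree $l$ is $\mathbb H^q(H_l,\F_l)^*$. Put $\mathsf M=\mathsf M(\mathcal K(L))$, and let $\mathsf H_q$ be its $q$th homology module. Our assumption says that $(\mathsf H_j)_n\neq0$.

\emph{Step 1: if $I\subseteq D$ and $H^0(B(-I))=0$, then $\Tor_q^{\K[u_y:\,y\in I]}(\mathsf M,\K)$ vanishes in degrees $l>q$.} In degree $l$, this group is dual to the $q$th hypercohomology of the total complex of
\[
\mathcal K(L)_l\to\bigoplus_{y\in I}i_{y*}\mathcal K(L)_{l-1}\to\bigoplus_{\{y,y'\}\subseteq I}i_{y*}i_{y'*}\mathcal K(L)_{l-2}\to\cdots.
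\]
Let $W^y\subset W_l$ be the copy of $W_{l-1}$ given by \eqref{sc}. For $I'\subseteq I$, the intersection of the $W^y$ with $y\in I'$ is a copy of $W_{l-|I'|}$, of codimension $2|I'|$, or is empty. It is therefore enough to show that the degree $m$ part of
\begin{equation}\label{cube}
T(B)\otimes\bigotimes_{y\in I}\,[\mO_{W_l}\to\mO_{W^y}]
\end{equation}
has no hypercohomology in degrees less than $l-m$.

By the last assertion of Lemma~\ref{point}, $W^y$ is cut out by two global sections of $T(y)$, of degrees $0$ and $1$. Since $W_l$ is Cohen--Macaulay and the $W^y$ meet properly, the tensor product \eqref{cube} is also the derived one. So we may replace its factor indexed by $y$ with the resolution
\[
T(-2y)\{-1\}\to T(-y)\oplus T(-y)\{-1\}
\]
of the ideal of $W^y$, placed in cohomological degrees $-1$ and $0$. The resulting complex is made of bundles $T(B')\{-w\}$ in cohomological degree $-v$, with $v\leq w$ and $B'\subseteq B(-I)$. The degree $m$ part of such a bundle is $\Sym^{m-w}E\otimes T(B')$. By Corollary~\ref{low} it contributes only in degrees at least $l-(m-w)-v\geq l-m$. This proves Step 1.

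In particular each of these $\Tor$ groups is finite dimensional. As $\mathsf M$ is bounded below in both gradings, it has a minimal free resolution over $\K[u_y:y\in I]$, and the terms of this resolution have finite rank. So every $\mathsf H_q$ is finitely generated over $\K[u_y:y\in I]$.

\emph{Step 2: for some $q\geq j$, the sheaf $\widetilde{\mathsf H}_q$ on $\PP=\operatorname{Proj}Q$ has nonempty support of dimension at least $q-j$.} Take $I=D$, and let $P_\bullet$ be the minimal free resolution of $\mathsf M$ over $Q$. By Step 1, $P_q$ is generated in degrees at most $q$. Let $s=|D|$. The $j$th homology of $R\Gamma_{Q_+}(\mathsf M)$ is a subquotient of $H^s_{Q_+}(P_{j+s})$, so it vanishes in degrees greater than $j$. As $n>j$, the space $(\mathsf H_j)_n$ injects into $\mathbb H^{-j}(\PP,\widetilde P_\bullet(n))$. By the hypercohomology spectral sequence, $H^{q-j}(\PP,\widetilde{\mathsf H}_q(n))\neq0$ for some $q\geq j$. This proves Step 2.

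For $F\subseteq D$, let $\PP_F\subset\PP$ be the set where $u_y\neq0$ exactly for $y\in F$. Choose $F$ so that the support of $\widetilde{\mathsf H}_q$ meets $\PP_F$ in a nonempty set of dimension at least $q-j$. Put $b=h^0(B(F-D))$.

\emph{Step 3: $q-j\leq b-1$.} Since $H^0(B(-D))=0$, there is a set $F'\subseteq F$ of $b$ points such that Step 1 applies to $I=(D\setminus F)\cup F'$. Hence $\mathsf H_q/(u_y:y\notin F)\mathsf H_q$ is finite over a polynomial ring in $b$ variables. This gives the inequality, and in particular $b>0$.

\emph{Step 4: $a-q\leq h^0(L(-F))$.} Let $L'$ be a line bundle, let $x\in F$, and suppose that $t\in H^0(L')$ does not vanish at $x$. Then $H^0(L')=H^0(L'(-x))\oplus\K t$. Up to a shift, the cone of $\mathcal K(L'(-x))\to\mathcal K(L')$ is a strand of the Koszul complex, with respect to $H^0(L'(-x))$, of the two-term complex
\[
\Sym E_{L'(-x)}\oplus\Sym E_{L'}\{-1\}\longrightarrow\Sym E_{L'},\qquad(f',f)\mapsto f'+tf,
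\]
tensored with $T(B)$. This map is onto by \eqref{sa}. On $X_x$, sequence \eqref{sb} identifies $\Sym E_{l,L'}$ with the polynomial ring $(\Sym E_{l-1,L'(-x)})[t]$, and $f'$ maps to the constant polynomial $u_xf'$. So $f'+tf=0$ implies $u_xf'=0$ and $f|_{X_x}=0$. Thus $u_x$ is zero on the kernel. It follows that $\mathsf M(\mathcal K(L'))\to\mathsf M(\mathcal K(L'(-x)))$ becomes a quasi-isomorphism after inverting $u_x$.

Starting from $L$, subtract points of $F$ in this way until we reach a bundle $L'$ with $H^0(L')=H^0(L(-F))$. Since $\widetilde{\mathsf H}_q$ is nonzero at a point of $\PP_F$, the $q$th homology of $\mathsf M(\mathcal K(L'))$ is nonzero. But $\mathcal K(L')$ has no terms in degrees less than $a-h^0(L')$. This proves Step 4.

Steps 3 and 4 give $a-j<h^0(L(-F))+b$. Let $Y$ be the union of the components on which $F$ contains at least half of the points of $D$. By the choice of $D$, sections of $L(-F)$ vanish on $Y$, and sections of $B(F-D)$ vanish on the other components. So $h^0(L(-F))\leq h^0(L\otimes\I_Y)$ and $0<b\leq h^0_Y(B)$.
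\end{proof}

\subsection{The ideal of $\Sigma_{k-1}$ in $\Sigma_k$}

For the rest of this section we assume the following.

\begin{hyp}\label{H}
We have $n\geq1$ and $p\geq0$, and $L$ satisfies $(*_{2n-1+p})$.
\end{hyp}

Then $H^1(L)=0$ and $L$ separates $2n$ points. In particular $h^0(L)\geq2n$. The hypothesis remains true if $n$ is lowered, or if $(L,n)$ is replaced by $(L(-x),n-1)$, as long as $n$ stays positive.

\begin{prop}\label{van}
Assume Hypothesis~\ref{H}.
\begin{enumerate}
\item If $B=\mO_C$ or $B=\mO_C(-x)$, then $H^q(W_n,T(B)(-Z_n))=0$ for $q>0$. Moreover $\Tor_i^S(H^0(W_n,T(B)(-Z_n)),\K)$ is concentrated in degree $n+i$ for $i\leq p$, and for all $i$ if $p_a(C)=0$.
\item The vanishing $H^q(W_n,T(B)(-Z_n))=0$ for $q>0$ also holds if $B$ is acyclic, or if $B=\omega(-D)$ for an effective divisor $D$ of smooth points with $h^0(\mO_C(D))=1$.
\item If $H^1(B)=0$, then $H^q(W_n,T(B))=0$ for $q>0$.
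\end{enumerate}
\end{prop}

\begin{proof}
The subbundle $W_n\subseteq H_n\times V^*$ has a Koszul resolution with terms $\wedge^bM\otimes S(-b)$, whose differentials vanish modulo $\m$. Hence, as in Kempf's method \cite[\S5.1]{We}, $R\Gamma(W_n,T(B)(-Z_n))$ is represented by a minimal free complex whose term in homological degree $i$ is
\[
\bigoplus_{q\geq0}H^q(H_n,\wedge^{i+q}M\otimes A\otimes T(B))\otimes S(-n-i-q).
\]
The bundle $M$ has rank $h^0(L)-n$ and determinant $(\det E)^{-1}$. So the group displayed is Serre dual to $H^{n-q}(\wedge^aM\otimes T(\omega\otimes B^{-1}))$, with $a=h^0(L)-n-i-q$. If it is nonzero for some $q>0$, Theorem~\ref{linsyz} gives a subcurve $Y$ with
\[
h^0_Y(\omega\otimes B^{-1})>0,\qquad h^0(L)-2n-i<h^0(L\otimes\I_Y)+h^0_Y(\omega\otimes B^{-1}).
\]

In case (1) we have $h^0_Y(\omega\otimes B^{-1})=h^0(\omega_Y)$, because $H^0(\omega(x))=H^0(\omega)$. So $p_a(C)>0$, and Lemma~\ref{numerical}(2) gives $i>p$. If $B$ is acyclic there is no such $Y$. If $B=\omega(-D)$, then $Y=C$ and $i\geq h^0(L)-2n\geq0$. In every case the complex has no terms with $i<0$, so it is the minimal free resolution of $H^0$. This proves (1) and (2).

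For acyclic $B$, part (3) follows from (2) and Theorem~\ref{acyclic}. If $h^0(B)>0$, choose $x$ with $H^1(B(-x))=0$. Then use \eqref{sT} and induction on $n$ and $h^0(B)$.
\end{proof}

Put $J_n=H^0(W_n,\mO(-Z_n))$, an ideal of $H^0(W_n,\mO)$, and $J_0=\K$.

\begin{prop}\label{ideal}
Under Hypothesis~\ref{H} we have $J_n\subseteq R_n$, and there are exact sequences
\begin{gather}
0\to J_n\to R_n\to R_{n-1}\to0,\label{J}\\
0\to H^0(W_n,\mO(-Z_n-X_x))\to R_n\to R_{n-1}(L(-x))[t]\to0.\label{Jx}
\end{gather}
\end{prop}

\begin{proof}
The sequences follow from the inclusion and Lemma~\ref{divisor}. By Proposition~\ref{van}(1), the $S$-module $J_n$ is generated by the elements $f=s\Delta_{n,L}$ with $s\in H^0(A)$. We must show that such an $f$ comes from $\Sym^nV$.

Let $\Lambda=\K$ in characteristic zero, and let $\Lambda$ be the ring of Witt vectors of $\K$ otherwise. The curve $C\subset\PP^r$ is a local complete intersection, and its normal bundle has no $H^1$ because $H^1(L)=0$. So it lifts to a flat family $\mathcal C\subset\PP^r_\Lambda$. The relative Hilbert scheme is flat, and $H^1(A)=0$ by Proposition~\ref{van}(1), so $s$ lifts too. We now work over $\Lambda$, keeping the same notation.

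Let $\Omega\subset\mathcal C^n$ be the set of $(x_1,\dots,x_n)$ with at most one coordinate outside the smooth locus. The product of the ideals of the $x_i$ defines a map from $\Omega$ to the Hilbert scheme. Let $w_i\in L^*|_{x_i}$, and let $(e_j)$ and $(s_j)$ be local bases of $E_{n,\mO}$ and $E$. Then
\[
\Delta_{n,L}\Bigl(\sum t_iw_i\Bigr)=t_1\cdots t_n\,\det(e_j(x_i))\det(w_i(s_j)).
\]
Hence $f(\sum t_iw_i)=t_1\cdots t_n\,\sigma(w_1,\dots,w_n)$, where $\sigma$ is a symmetric section of $L^{\boxtimes n}$ on $\Omega$ which vanishes on the diagonals. The complement of $\Omega$ has codimension at least two in the Cohen--Macaulay scheme $\mathcal C^n$. So $\sigma\in V^{\otimes n}$. It is a symmetric multilinear form on $V^*$ which vanishes when two arguments lie over the same point of $\mathcal C$.

Choose a basis $v_0,\dots,v_r$ of $V^*$ lying over smooth $\Lambda$-points of $\mathcal C$, with dual basis $z_0,\dots,z_r$. Put
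\[
\Phi=\sum_{i_1<\dots<i_n}\sigma(v_{i_1},\dots,v_{i_n})\,z_{i_1}\cdots z_{i_n}\in\Sym^nV.
\]
Then $n!\,\Phi(v)=\sigma(v,\dots,v)$. Taking $v=\sum t_iw_i$ gives $n!\,\Phi=n!\,f$ over the sets of distinct smooth points, and hence on all of $W_n$. As $W_n$ is flat over $\Lambda$, we may cancel $n!$. Reducing to $\K$ finishes the proof.
\end{proof}

\subsection{The last local cohomology module}

For a graded vector space $N$, write $[N]$ for its Hilbert series in the variable $t$. Inequalities between series are meant coefficientwise. Put
\[
y_j(L,B)=\sum_q(-1)^q\,[H^q(W_j(L),T(B))],\qquad\text{so that }y_0=1,
\]
and $y_{-1}=0$. By \eqref{duality} and Proposition~\ref{van}(1), for $j\leq n$ we have
\begin{equation}\label{dualJ}
H^{2j-q}_\m(J_j)^\vee\cong H^q(W_j,T(\omega)).
\end{equation}
Together with \eqref{J}, this gives, for $l\leq n$,
\begin{equation}\label{euler}
\sum_i(-1)^i\,[H^i_\m(R_l)^\vee]=\sum_{j=0}^{l}y_j(L,\omega).
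\end{equation}

\begin{lemma}\label{bound}
Under Hypothesis~\ref{H}, $[H^1(W_n,T(\omega))]\leq\sum_{j=0}^{n-1}y_j(L,\omega)$.
\end{lemma}

\begin{proof}
We prove the inequality with $\omega$ replaced by any $B=\omega(-D)$ as in Proposition~\ref{van}(2). These bundles have $h^1(B)=1$. We use induction on $n$ and on $h^0(B)$; for $n=0$ both sides are zero.

If $h^0(B)>0$, choose $x$ which is not a base point of $B$. Then $B(-x)$ is of the same type, and \eqref{sT} gives
\begin{align*}
[H^1(W_n,T(B))]&\leq[H^1(W_n,T(B(-x)))]+\frac{[H^1(W_{n-1}(L(-x)),T(B))]}{1-t},\\
y_j(L,B)&=y_j(L,B(-x))+\frac{y_{j-1}(L(-x),B)}{1-t}.
\end{align*}
The inequality follows by induction.

If $h^0(B)=0$, choose $x\notin D$. Then $\alpha=B(x)$ is acyclic. Let $1\leq j\leq n$. Restricting \eqref{sT} for $\alpha$ to $Z_j$ and applying Theorem~\ref{acyclic}, we get
\[
H^q(Z_j,T(B))\cong H^{q-1}(Z_j\cap X_x,T(\alpha)).
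\]
By Lemma~\ref{point}(2), $Z_j\cap X_x$ is the sum of two Cartier divisors on $W_j|_{X_x}$. One is $\{\tau=0\}\cong W_{j-1}$. The other is the preimage $Z'$ of $Z_{j-1}(L(-x))$. By \eqref{sb} and Theorem~\ref{acyclic}, $T(\alpha)$ has no cohomology on $Z'$. By Lemma~\ref{point}(1), $Z'$ restricts to $Z_{j-1}+X_x$ on $W_{j-1}$. Therefore
\[
H^q(Z_j,T(B))\cong H^{q-1}(W_{j-1},T(B)(-Z_{j-1})).
\]
Put $w_j=[H^0(W_j,T(B)(-Z_j))]$. By Proposition~\ref{van}(2) we conclude that $y_j(L,B)=w_j-w_{j-1}$ and $[H^1(W_n,T(B))]=w_{n-1}$. Since $y_0=w_0$, equality holds in this case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The bundle $L$ is very ample by Lemma~\ref{numerical}. We show by induction on $n$ that $R_n(L)$ is Cohen--Macaulay whenever $L$ satisfies $(*_{2n-1})$, starting from $R_0=\K$. Recall that $\dim R_n=2n$.

Let $J'$ be the first term of \eqref{Jx}. By Proposition~\ref{van}(1) and \eqref{duality}, $H^{2n-q}_\m(J')$ is dual to $H^q(W_n,T(\omega(x)))$. This vanishes for $q>0$ by Proposition~\ref{van}(3). The last term of \eqref{Jx} has depth $2n-1$ by induction. So $H^i_\m(R_n)=0$ for $i\leq2n-2$.

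Now \eqref{J} gives an exact sequence
\[
0\to H^{2n-2}_\m(R_{n-1})\to H^{2n-1}_\m(J_n)\to H^{2n-1}_\m(R_n)\to0.
\]
Since $R_{n-1}$ is Cohen--Macaulay, \eqref{dualJ} and \eqref{euler} yield
\[
[H^{2n-1}_\m(R_n)^\vee]=[H^1(W_n,T(\omega))]-\sum_{j=0}^{n-1}y_j(L,\omega).
\]
The right side is $\leq0$ by Lemma~\ref{bound}. Hence $H^{2n-1}_\m(R_n)=0$, and $R_n$ is Cohen--Macaulay. Take $n=k+1$.
\end{proof}

\begin{cor}\label{normal}
If $C$ is smooth of genus $g$ and $\deg L\geq2g+2k+1$, then $S_{\Sigma_k}$ is a normal domain.
\end{cor}

\begin{proof}
Let $n=k+1$ and $f\in J_n$. Then $fH^0(W_n,\mO)\subseteq R_n$, so $(R_n)_f=H^0(W_n,\mO)_f$. Over $\{f\neq0\}$ the map $W_n\to\Spec R_n$ is proper and injective, hence finite, hence an isomorphism. As $W_n$ is smooth, $\Spec R_n$ is smooth outside $\Spec R_{n-1}$, which has codimension two. Serre's criterion applies.
\end{proof}

\section{Betti diagrams}

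We now read off the shape of the resolution, and then consider how $\Sigma_k$ behaves when the curve degenerates.

\subsection{The two ends of the resolution}

\begin{proof}[Proof of Theorem~\ref{betti}]
Let $n=k+1$. Choose coordinates so that the coordinate points lie on $C$. Then $\Sigma_k$ contains all coordinate $k$-planes, so $I_{\Sigma_k}$ contains no nonzero form of degree at most $n$. Hence $\beta_{i,j}=0$ for $i\geq1$ and $j<i+n$. By \eqref{J}, the module $R_n$ has a filtration with quotients $J_0,\dots,J_n$. So Proposition~\ref{van}(1) gives $\beta_{i,j}=0$ for $j>i+n$, provided that $i\leq p$ or $g=0$. This proves (1) and (3).

By Theorem~\ref{main} and \eqref{euler}, the canonical module of $R_n$ has Hilbert series $\sum_{j\leq n}y_j(L,\omega)$. So it vanishes in negative degrees, and its part of degree zero has dimension $\sum_{j\leq n}\chi(H_j,T(\omega))$. For every line bundle $B$,
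\[
\sum_{j\geq0}\chi(H_j,T(B))\,s^j=(1-s)^{-\chi(B)}.
\]
Indeed, this holds for acyclic $B$ by Corollary~\ref{low}, and such bundles exist by the proof of Lemma~\ref{bound}. By \eqref{sT}, both sides are multiplied by $1-s$ when $B$ is replaced by $B(-x)$.

Since $\chi(\omega)=g-1$, the dimension in question is the coefficient of $s^n$ in $(1-s)^{-g}$, namely $\binom{g+k}{k+1}$. It is positive when $g>0$. The resolution of $R_n$ has length $r+1-2n$ and is dual to that of the canonical module, so (2) follows.
\end{proof}

\subsection{Degenerations}

\begin{cor}\label{flat}
Let $\mathcal C\subset\PP^r_\Lambda$ be a flat family of curves over a discrete valuation ring $\Lambda$. Suppose that both geometric fibers are embedded as in Theorem~\ref{main}. Then their varieties $\Sigma_k$ have the same Hilbert function, and that of the special fiber is the flat limit of that of the generic fiber.
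\end{cor}

\begin{proof}
By \eqref{J} and Proposition~\ref{van}(1),
\[
\dim(S_{\Sigma_k})_m=\sum_{j=0}^{k+1}\chi(H_j,\Sym^{m-j}E_{j,L}\otimes A_{j,L}).
\]
These numbers are constant in the family by Lemma~\ref{hilb}. The flat limit contains the secant variety of the special fiber, because smooth points lift to sections after extending $\Lambda$. The two schemes have the same Hilbert polynomial, so they are equal.
\end{proof}

\begin{ex}
Let $C$ be a stable curve of genus $g\geq2$, and let $L=\omega^\nu$ with $\nu\geq3$. For a connected subcurve $Y\neq C$ we have $\deg\omega|_Y\geq\max(1,2p_a(Y)-1)$. Hence $\deg L|_Y\geq2p_a(Y)+\nu-2$, and this also holds for $Y=C$. So for $\nu\geq2k+3+p$, the variety $\Sigma_k$ of every $\nu$-canonical stable curve is ACM and satisfies $N_{k+2,p}$.
\end{ex}

Our last example shows that planarity cannot be omitted.

\begin{ex}\label{nonplanar}
Let $l_1,l_2,l_3$ be the coordinate axes of $\A^3$, and let $l_4$ be the line spanned by $(1,1,1)$. Their union is the complete intersection $z_1z_2=z_2z_3=z_3z_1$. Let $C$ be a curve with a point $o$ formally isomorphic to the vertex of this cone. Integral examples with no other singularity are obtained by gluing four points of a smooth curve. We claim that if $k\geq1$ and $L$ separates $2k+2$ points, then $\Sigma_k$ is not Cohen--Macaulay.

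Let $H_n^\circ$ be the closure of the locus of reduced subschemes in $H_n$. Let $\xi_0$ be the scheme of length two at $o$ with direction $(1,1,0)$. This direction lies in the planes $\langle l_1,l_2\rangle$ and $\langle l_3,l_4\rangle$, and in no other plane $\langle l_i,l_j\rangle$. So the completion of $H_2^\circ$ at $\xi_0$ is the union of two surfaces, the closures of $l_1\times l_2$ and of $l_3\times l_4$. They meet only at $\xi_0$.

Let $\xi$ be the union of $\xi_0$ and $k-1$ distinct smooth points, and let $q\in\langle\xi\rangle$ be general. Then $q$ lies in the span of no shorter subscheme of $C$. Since $L$ separates $2k+2$ points, the map $\PP(E)|_{H_{k+1}^\circ}\to\Sigma_k$ is finite and bijective over a neighborhood of $q$, hence a universal homeomorphism there. It follows that $\Spec\widehat\mO_{\Sigma_k,q}$ is the union of two closed sets of dimension $2k+1$ which meet in codimension two. The spectrum of a Cohen--Macaulay local ring is connected in codimension one \cite{Ha}. So $\Sigma_k$ is not Cohen--Macaulay at $q$.
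\end{ex}

\begin{thebibliography}{99}

\bibitem{AKP} D. Agostini, M. Kummer and J. Park, \emph{Ulrich sheaves and determinantal representations for higher secant varieties of curves}, arXiv:2607.22247.

\bibitem{AIK} A. Altman, A. Iarrobino and S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1--12.

\bibitem{AK} A. Altman and S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979), 775--790.

\bibitem{Ar} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011), 1215--1226.

\bibitem{BF} E. Ballico and M. Franciosi, \emph{On property $N_p$ for algebraic curves}, Kodai Math. J. 23 (2000), 432--441.

\bibitem{Be} A. Bertram, \emph{Moduli of rank-2 vector bundles, theta divisors, and the geometry of curves in projective space}, J. Differential Geom. 35 (1992), 429--469.

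\bibitem{BRSV} G. Burnham, Z. Rosen, J. Sidman and P. Vermeire, \emph{Line arrangements modeling curves of high degree: equations, syzygies and secants}, arXiv:1201.5010.

\bibitem{CFHR} F. Catanese, M. Franciosi, K. Hulek and M. Reid, \emph{Embeddings of curves and surfaces}, Nagoya Math. J. 154 (1999), 185--220.

\bibitem{ENP1} L. Ein, W. Niu and J. Park, \emph{Singularities and syzygies of secant varieties of nonsingular projective curves}, Invent. Math. 222 (2020), 615--665.

\bibitem{ENP2} L. Ein, W. Niu and J. Park, \emph{Some local and global properties of secant varieties of nonsingular projective curves}, arXiv:2604.26054.

\bibitem{FT} M. Franciosi and E. Tenni, \emph{The canonical ring of a 3-connected curve}, Rend. Lincei Mat. Appl. 25 (2014), 37--51.

\bibitem{Gr1} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984), 125--171.

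\bibitem{Gr2} M. Green, \emph{The Eisenbud--Koh--Stillman conjecture on linear syzygies}, Invent. Math. 136 (1999), 411--418.

\bibitem{Ha} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962), 497--508.

\bibitem{Pr} A. Premet, \emph{Nilpotent commuting varieties of reductive Lie algebras}, Invent. Math. 154 (2003), 653--683.

\bibitem{Ran} Z. Ran, \emph{On the syzygies of reducible curves}, arXiv:1303.6002.

\bibitem{SV} J. Sidman and P. Vermeire, \emph{Syzygies of the secant variety of a curve}, Algebra Number Theory 3 (2009), 445--465.

\bibitem{We} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Math. 149, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
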